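\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\lam}{\lambda}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\TW}{\mathrm{TW}}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\wto}{\rightharpoonup}

\begin{document}
\title{Exact Sum Rules for Half-Line Schr\"odinger Operators with Square-Integrable Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
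\maketitle

\begin{abstract}
We show that the squared $L^2$ norm of the potential of a Dirichlet Schr\"odinger operator on the half-line is exactly a relative entropy of its spectral measure plus a sum over its negative eigenvalues. This turns the Killip--Simon theorem for Schr\"odinger operators into an identity with nonnegative terms. We also prove a companion identity for the Airy (Stark) operator, and use it to determine all the spectra and norming constants of its $L^2$ perturbations. As an application, we obtain a large deviation principle for the $\mathrm{Airy}_\beta$ point process as $\beta\to\infty$, with an explicit convex rate function. Both identities are derived from Jacobi matrices, through the convergence of the corner entry of the resolvent to the Weyl function.
\end{abstract}

\section{Introduction}

Let $V$ be a real function in $L^2=L^2(\R_+)$ and let $\theta\in\{0,1\}$. We consider the operator
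\begin{equation}
H_{\theta,V}=-\frac{d^2}{dx^2}+\theta x+V
\end{equation}
on $L^2$, with the Dirichlet condition at the origin. It is a perturbation of the free Laplacian if $\theta=0$, and of the Airy operator, also called the half-line Stark operator, if $\theta=1$. For $z\notin\R$ the equation $-\varphi''+(\theta x+V)\varphi=z\varphi$ has exactly one solution $\varphi_z\in L^2$ with $\varphi_z(0)=1$. The Weyl function $m$ and the spectral measure $\mu_{\theta,V}$ are defined by
\begin{equation}\label{weyl}
m(z)=\varphi_z'(0),\qquad \Im m(z)=\Im z\int\frac{d\mu_{\theta,V}(\lam)}{|\lam-z|^2}.
\end{equation}
By the theorem of Borg and Marchenko, this measure determines $V$. We ask which measures occur, and how $\|V\|$ can be read off from the measure.

For Hilbert--Schmidt perturbations of the free Jacobi matrix, both questions are answered by one identity with nonnegative terms, the sum rule of Killip and Simon \cite{KS03}. Gamboa, Nagel and Rouault \cite{GNR} explained it as an equality between two large deviation rate functions for the Gaussian $\beta$-ensemble. The extension of this picture to Schr\"odinger operators is among the problems raised in \cite{BSZ}.

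Less is known in the continuum. Trace formulas for $\int V^2$ go back to Buslaev and Faddeev \cite{BF}, but on the half-line they require smoothness and contain terms of indefinite sign. Killip and Simon \cite{KS09} characterized the measures $\mu_{0,V}$ by four conditions. These include a quasi-Szeg\H{o} condition and a separate condition at high energy, expressed through local averages or a maximal function. The conditions do not add up to a formula for $\|V\|$. Our first result supplies such a formula.

Put $G(t)=t-1-\log t\ge0$, with $G(0)=\infty$. Let $\mu_0=\pi^{-1}\sqrt{\lam}\,\mathbf 1_{\lam>0}\,d\lam$, which is the spectral measure for $\theta=0$ and $V=0$. Given a positive Radon measure $\mu$ on $\R$, write $\mu=f\mu_0+\mu_s$ with $\mu_s\perp\mu_0$. In particular $\mu_s$ contains all of $\mu$ on $(-\infty,0]$. If $\mu$ is purely atomic on $(-\infty,0)$, with atoms at the points $E_j$, we set
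\begin{equation}
\cE_0(\mu)=\int G(f)\,d\mu_0+\mu_s(\R)+\frac43\sum_j|E_j|^{3/2}.
\end{equation}
Otherwise we set $\cE_0(\mu)=\infty$.

\begin{theorem}\label{thfree}
The map $V\mapsto\mu_{0,V}$ is a bijection from the real functions in $L^2$ onto the measures with $\cE_0(\mu)<\infty$, and
\begin{equation}\label{sumfree}
\frac14\int_0^\infty V(x)^2\,dx=\cE_0(\mu_{0,V}).
\end{equation}
More generally, \eqref{sumfree} holds in $[0,\infty]$ for every real $V\in L^1_{\rm loc}([0,\infty))$ that is limit point at infinity.
\end{theorem}

\begin{remark}
Keeping only the contribution of the negative half-line in \eqref{sumfree} gives
\[
\sum_j|E_j|^{3/2}\le\frac3{16}\int_0^\infty V^2-\frac34\sum_j\mu_{0,V}(\{E_j\}).
\]
This is Schimmer's refinement \cite{Sch} of the sharp Lieb--Thirring inequality, and \eqref{sumfree} identifies the deficit in it. The theorem also shows that a singular measure on $[0,\infty)$ is the embedded singular part for some $L^2$ potential if and only if it is finite. The least value of $\|V\|^2$ that produces it is four times its mass.
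\end{remark}

The method comes from random matrix theory. In his study of the spherical Sherrington--Kirkpatrick model, Kivimae \cite{Kiv} showed that the corner entry of the resolvent of a tridiagonal matrix, rescaled at the edge and with a divergent constant removed, converges to the Weyl function of the limiting operator. His proof controls a discrete derivative up to the boundary. This goes beyond the convergence of eigenvalues and eigenvectors in \cite{RRV,BV}, and it is what is needed to follow a spectral measure to the limit.

We apply this idea to deterministic matrices. We need it when the coefficients converge only weakly in $L^2$ and the limit may have continuous spectrum, so we prove it in that setting. It lets us carry an identity for Jacobi matrices to the continuum twice, once starting from the potential and once starting from the measure. Each passage loses an inequality, and the two inequalities point in opposite directions. The use of two semicontinuity arguments to prove a sum rule is due to \cite{KS03}.

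Our second result concerns $\theta=1$, where the spectrum is discrete. Let $\lam_1(V)<\lam_2(V)<\cdots$ be the eigenvalues of $H_{1,V}$ and let $\psi_k$ be the real normalized eigenfunctions. Then
\begin{equation}\label{atoms}
\mu_{1,V}=\sum_{k\ge1}\nu_k(V)\,\delta_{\lam_k(V)},\qquad \nu_k(V)=\psi_k'(0)^2 .
\end{equation}
For $V=0$ we have $\nu_k=1$ and $\lam_k=a_k$, where $0<a_1<a_2<\cdots$ are the zeros of $\Ai(-\,\cdot)$.

The spectral data of $L^2$ potentials on a bounded interval are described in \cite{PT}. For the harmonic oscillator, a description is given in \cite{CKK} under the assumption $V',xV\in L^2$. For the Stark operator, asymptotics of the data are known when $V$ and $V'$ lie in a weighted $L^2$ space \cite{TU}, and a reconstruction procedure is known under decay assumptions \cite{LK}. We know of no earlier description of the data of $L^2$ potentials.

For a strictly increasing sequence $\lam=(\lam_k)$ and a positive sequence $\nu=(\nu_k)$, define
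\begin{equation}\label{rdef}
r_{jk}=\frac{\lam_j-\lam_k}{a_j-a_k}\quad(j\ne k),\qquad r_{kk}=\nu_k,\qquad \cE_1(\lam,\nu)=\sum_{j,k\ge1}G(r_{jk}).
\end{equation}
Let $\cD$ be the set of such pairs for which
\[
\lam_k-a_k\to0\qquad\text{and}\qquad\sum_{j,k\ge1}(r_{jk}-1)^2<\infty .
\]
We measure distances in $\cD$ by the $\ell^2$ distance between the arrays $(r_{jk})$.

\begin{theorem}\label{thairy}
The map $V\mapsto(\lam(V),\nu(V))$ is a homeomorphism from the real functions in $L^2$ onto $\cD$, and
\begin{equation}\label{sumairy}
\frac14\int_0^\infty V(x)^2\,dx=\sum_{k\ge1}G(\nu_k)+\sum_{j\ne k}G\Big(\frac{\lam_j-\lam_k}{a_j-a_k}\Big).
\end{equation}
\end{theorem}

The eigenvalues and the norming constants appear separately in \eqref{sumairy}, and the right side is convex in both. For $\lam\in\R^\N$ put
\[
I(\lam)=\sum_{j<k}G\Big(\frac{\lam_j-\lam_k}{a_j-a_k}\Big)
\]
if $\lam$ is strictly increasing and $\lam_k-a_k\to0$, and put $I(\lam)=\infty$ otherwise.

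\begin{corr}\label{corspec}
A sequence $\lam$ is the spectrum of $H_{1,V}$ for some $V\in L^2$ if and only if $I(\lam)<\infty$. Exactly one of these potentials has least norm. It is the one with all $\nu_k=1$, and it satisfies $\|V\|^2=8I(\lam)$.

More generally, let $K\subset\R^\N$ be convex, closed in the product topology, and such that $I$ is finite somewhere on $K$. Then exactly one potential has least norm among those with $\lam(V)\in K$.
\end{corr}

Finally, let $B$ be a standard Brownian motion and let $\Lambda^\beta=(\Lambda^\beta_1<\Lambda_2^\beta<\cdots)$ be the eigenvalues of the stochastic Airy operator $-d^2/dx^2+x+2\beta^{-1/2}B'$. By \cite{RRV}, $-\Lambda^\beta$ is the $\mathrm{Airy}_\beta$ point process and $-\Lambda^\beta_1$ has the Tracy--Widom law $\TW_\beta$. The Gaussian fluctuations as $\beta\to\infty$ are studied in \cite{EPS,GK}. Large deviations in this limit were derived by saddle point arguments in \cite{CLS}, where Painlev\'e II was found to govern the rate function of $\TW_\beta$.

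\begin{theorem}\label{thldp}
As $\beta\to\infty$, $\Lambda^\beta$ satisfies the large deviation principle in $\R^\N$, with the product topology, with speed $\beta$ and good rate function $I$.

In particular, $\TW_\beta$ satisfies it with the rate function $\Phi(s)=\min\{I(\lam):\lam_1=-s\}$, which is finite and strictly convex. We have $\Phi(s)=\|V_s\|^2/8$, where $V_s$ is the unique potential of least norm with $\lam_1=-s$. It has the form $V_s=c\psi_1^2$ for a real constant $c$, so that $\psi_1$ solves the Painlev\'e II equation $\psi''=(x+s)\psi+c\psi^3$.
\end{theorem}

Section \ref{secjacobi} contains the two identities for Jacobi matrices from which we start. In Section \ref{secmain} we state our convergence result, Proposition \ref{key}, and deduce the three theorems from it. We then reduce it to the convergence of Weyl functions, Proposition \ref{weylconv}, which is proved at the end of that section. Section \ref{secprelim} collects the facts about the continuum operators and the space $\cD$ that are used along the way.

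\subsection{Notation}
All potentials are real. We write $\|\cdot\|$ for the norm of $L^2$ and $\wto$ for weak convergence in $L^2$. Vague convergence of measures means convergence against $C_c(\R)$. The letters $c,C$ denote positive constants that do not depend on the mesh $h$ introduced below. For Radon measures $\rho$ and $\mu=f\rho+\mu_s$ with $\mu_s\perp\rho$, we write
\[
\cK(\mu|\rho)=\int G(f)\,d\rho+\mu_s(\R).
\]

\section{Sum Rules for Jacobi Matrices}\label{secjacobi}

Fix $\theta\in\{0,1\}$ and a mesh $h\in(0,1/2]$. A Jacobi matrix $J$ is a real symmetric tridiagonal matrix with diagonal entries $d_k$ and off-diagonal entries $b_k>0$, $k\ge1$. If $\theta=0$, we take $J$ semi-infinite and bounded. If $\theta=1$, we require $N=h^{-3}$ to be an integer and take $J$ of size $N\times N$. Every probability measure with infinite compact support, respectively with exactly $N$ atoms, is the spectral measure at $e_1$ of one such matrix.

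Let $s_k=(1-\theta kh^3)^{1/2}$, and let $J^\circ$ be the matrix with $d_k=0$ and $b_k=s_k$. We define the \emph{action} of $J$ and its rescaling at the edge by
\begin{equation}\label{action}
\cS(J)=h^{-3}\Big(\frac12\sum_kd_k^2+\sum_ks_k^2\,G(b_k^2/s_k^2)\Big),\qquad H_J=h^{-2}(2-J).
\end{equation}
We let $\mu_J$ be $h^{-3}$ times the spectral measure of $H_J$ at $e_1$.

We first take $\theta=0$. The following is the $P_2$ sum rule of \cite{KS03}, multiplied by two as in \cite{GNR}.

\begin{theorem}[\cite{KS03}]\label{KS}
Suppose $J$ has essential spectrum $[-2,2]$. Let $w$ be the density of the absolutely continuous part of its spectral measure at $e_1$, and let $w_0(x)=\sqrt{4-x^2}/2\pi$. Then, as an identity in $[0,\infty]$,
\[
\frac12\sum_kd_k^2+\sum_kG(b_k^2)=\int_{-2}^2w_0\log\frac{w_0}{w}\,dx+\sum_x\int_2^{|x|}\sqrt{t^2-4}\,dt,
\]
where the last sum is over the eigenvalues $x$ of $J$ outside $[-2,2]$.
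\end{theorem}

Under the substitution $x=2-h^2\lam$, the measure $h^{-3}w_0\,dx$ becomes
\[
\mu_0^h=(1-h^2\lam/4)_+^{1/2}\,\mu_0 .
\]
Both $\mu_J$ and $\mu_0^h$ have mass $h^{-3}$, so the linear terms in $\cK(\mu_J|\mu_0^h)$ cancel. Theorem \ref{KS} therefore reads
\begin{equation}\label{KSscaled}
\cS(J)=\cK(\mu_J|\mu_0^h)+\sum_{E<0}\int_0^{|E|}\sqrt{4t+h^2t^2}\,dt+\mathcal R(J).
\end{equation}
Here $E$ runs over the negative eigenvalues of $H_J$, and $\mathcal R(J)\ge0$ is the contribution of the eigenvalues of $J$ below $-2$.

We now take $\theta=1$. Write $\mu_J=\sum_{k=1}^N\nu_k^J\delta_{\lam_k^J}$ with $\lam_1^J<\dots<\lam_N^J$, and let $a_k^h$ be the eigenvalues of $H_{J^\circ}$ in increasing order. Define $r^J_{jk}$ as in \eqref{rdef}, with $\lam^J,\nu^J,a^h$ in place of $\lam,\nu,a$. The next identity combines the determinant formula behind the tridiagonal model of Dumitriu and Edelman \cite{DE} with the equilibrium relation of Stieltjes for Hermite zeros.

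\begin{prop}\label{hermite}
For $\theta=1$ and every Jacobi matrix $J$,
\[
\cS(J)=\sum_{j,k=1}^NG(r^J_{jk})+\frac h2\sum_{k=1}^N(\lam_k^J-a_k^h)^2 .
\]
\end{prop}

\begin{proof}
Let $x_k=2-h^2\lam_k^J$ and $q_k=\nu^J_k/N$ be the eigenvalues and spectral weights of $J$. Let $x_k^\circ$ and $q_k^\circ$ be those of $J^\circ$.

The characteristic polynomial of $\sqrt NJ^\circ$ is the monic Hermite polynomial $\He_N$. After the first row and column are deleted, it is $\He_{N-1}=\He_N'/N$. Hence $q_k^\circ=1/N$. Evaluating $\He_N''-x\He_N'+N\He_N=0$ at a zero gives
\begin{equation}\label{stieltjes}
\sum_{j\ne k}\frac1{x_k^\circ-x_j^\circ}=\frac N2x_k^\circ .
\end{equation}

Computing the Gram determinant of $e_1,Je_1,\dots,J^{N-1}e_1$ in the standard basis and in the eigenbasis gives
\[
\prod_{k=1}^{N-1}b_k^{2(N-k)}=\prod_{k=1}^Nq_k\prod_{j<k}(x_j-x_k)^2 .
\]
We divide this by the same formula for $J^\circ$. Since $Ns_k^2=N-k$ and $\Tr J^2=\sum d_k^2+2\sum b_k^2$, we find
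\[
\cS(J)=\frac N2\sum_k\big(x_k^2-(x_k^\circ)^2\big)-\sum_{j,k}\log r^J_{jk}.
\]
Put $\xi_k=x_k-x_k^\circ$. We have $\sum_k(r_{kk}^J-1)=0$, and \eqref{stieltjes} gives $\sum_{j\ne k}(r^J_{jk}-1)=N\sum_k\xi_kx_k^\circ$. Therefore $\cS(J)=\sum_{j,k}G(r_{jk}^J)+\frac N2\sum_k\xi_k^2$. The claim follows because $Nh^4=h$.
\end{proof}

We will need two properties of the points $a_k^h$:
\begin{equation}\label{zeros}
\lim_{h\to0}a_k^h=a_k,\qquad a_k^h\ge(\pi(k-1))^{2/3}-1 .
\end{equation}
The first is the classical Airy asymptotics of the largest Hermite zeros \cite[Sections 6.32 and 8.9]{Sz}. For the second, note that the $a_k^h$ are positive, as $\|J^\circ\|<2$. They are the zeros of $y(\lam)=e^{-x^2/4}\He_N(x)$ with $x=\sqrt N(2-h^2\lam)$, and this function solves
\[
y''+(\lam-h^2\lam^2/4+h/2)\,y=0 .
\]
By Sturm comparison, consecutive zeros in $[0,a_k^h]$ are at least $\pi(1+a_k^h)^{-1/2}$ apart. This gives $\pi(k-1)\le(1+a_k^h)^{3/2}$.

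\section{Results on Jacobi Matrices of Bounded Action}\label{secmain}

In this section we identify the continuum limits of Jacobi matrices whose action stays bounded as $h\to0$, and we prove the theorems of the introduction.

\subsection{The Potential of a Jacobi Matrix}

We identify a sequence $(u_k)_{k\ge1}$ with the step function equal to $u_k$ on $((k-1)h,kh]$. Finite sequences are extended by zero. Thus $\|u\|^2=h\sum_k|u_k|^2$, and we write $(\cdot,\cdot)$ for the corresponding inner product. To a Jacobi matrix $J$ we attach the sequences
\[
U_k=-h^{-2}d_k,\qquad W_k=-2h^{-2}(b_k-s_k),\qquad V_J=U+W .
\]
We have $G(t^2)=(t-1)^2+2G(t)\ge(t-1)^2$, and so
\begin{equation}\label{apriori}
\tfrac12\|U\|^2+\tfrac14\|W\|^2\le\cS(J).
\end{equation}
We also have $G(t^2)\sim2(t-1)^2$ as $t\to1$. If $\|W\|$ stays bounded, then $|b_k-s_k|\le Ch^{3/2}$, so that
\begin{equation}\label{local}
h^{-3}\Big(\tfrac12d_k^2+s_k^2G(b_k^2/s_k^2)\Big)=\tfrac h2\,U_k^2+(1+o(1))\tfrac h2\,W_k^2
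\end{equation}
as $h\to0$, uniformly in $k\le h^{-2}$.

\subsection{The Continuum Limit}

\begin{prop}\label{key}
Let $h\to0$ along a sequence, and let $J=J_h$ be Jacobi matrices with $\sup\cS(J)<\infty$ and $V_J\wto V$. Then:
\begin{enumerate}
\item[(i)] $\mu_J\to\mu_{\theta,V}$ vaguely;
\item[(ii)] $\frac14\|V\|^2\le\liminf\cS(J)$;
\item[(iii)] if $\theta=1$, then $\lam_k^J\to\lam_k(V)$ and $\nu_k^J\to\nu_k(V)$ for every $k$.
\end{enumerate}
\end{prop}

We prove this in Sections \ref{secreduce} and \ref{secweyl}. By \eqref{apriori}, every sequence of bounded action has a subsequence to which the proposition applies. The next lemma shows that the bound in (ii) can be attained.

\begin{lem}\label{recovery}
For every $V\in L^2$ there are Jacobi matrices $J=J_h$, defined for all small admissible $h$, with $V_J\to V$ in $L^2$ and $\cS(J)\to\frac14\|V\|^2$. Only finitely many entries of $J-J^\circ$ are nonzero.
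\end{lem}

\begin{proof}
For $k\le h^{-2}$ let $U_k=W_k$ be half the mean of $V$ over $((k-1)h,kh]$. For larger $k$ let both vanish. Then $U=W\to V/2$ in $L^2$, and $b_k>0$ for small $h$. By \eqref{local}, $\cS(J)\to\|V/2\|^2$.
\end{proof}

\begin{corr}\label{weakcont}
Let $\theta=1$. If $V_n\wto V$, then $\lam_k(V_n)\to\lam_k(V)$ and $\nu_k(V_n)\to\nu_k(V)$ for every $k$.
\end{corr}

\begin{proof}
By Lemma \ref{recovery} and Proposition \ref{key}(iii), we can choose meshes $h_n\downarrow0$ and matrices $J_n$ with $\cS(J_n)\le\frac14\|V_n\|^2+1$ and $\|V_{J_n}-V_n\|\le1/n$, whose first $n$ eigenvalues and weights are within $1/n$ of those of $V_n$. Their actions are bounded and $V_{J_n}\wto V$. Now apply Proposition \ref{key}(iii) to $J_n$.
\end{proof}

\subsection{Proof of Theorem \ref{thfree}}

Here $\theta=0$. We use the following variational formula for the entropy:
\begin{equation}\label{dual}
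\cK(\mu|\rho)=\sup\Big\{\int g\,d\mu+\int\log(1-g)\,d\rho\ :\ g\in C_c(\R),\ g<1\Big\}.
\end{equation}
The left side dominates the right because $G(f)-gf-\log(1-g)=G((1-g)f)\ge0$ and $g<1$. For the converse, let $f_n$ be $f$ truncated to $[1/n,n]$, and redefine it to be $n$ on a $\rho$-null set carrying $\mu_s$. Take $g_n=(1-1/f_n)\mathbf 1_{[-n,n]}$. The functions $g_nf+\log(1-g_n)$ are nonnegative and converge to $G(f)$ $\rho$-almost everywhere, and $\int g_n\,d\mu_s\to\mu_s(\R)$. It remains to apply Fatou's lemma and to approximate each $g_n$ in $L^1(\mu+\rho)$ by functions in $C_c(\R)$ with values in $[1-n,1-1/n]$. By \eqref{dual}, $\cK$ is lower semicontinuous under vague convergence of both arguments.

\medskip\noindent\emph{Step 1: $\cE_0(\mu_{0,V})\le\frac14\|V\|^2$ for $V\in L^2$.}
Take $J$ from Lemma \ref{recovery}. Its essential spectrum is $[-2,2]$, so \eqref{KSscaled} applies. By Proposition \ref{key}, $\mu_J\to\mu_{0,V}$ vaguely. Also $\mu_0^h\to\mu_0$ vaguely. Hence
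\[
\cK(\mu_{0,V}|\mu_0)\le\liminf\cK(\mu_J|\mu_0^h).
\]
Let $E_1,\dots,E_n$ be distinct negative points in the support of $\mu_{0,V}$. By vague convergence they are limits of $n$ distinct eigenvalues of $H_J$. Since $\int_0^{|E|}\sqrt{4t+h^2t^2}\,dt\ge\frac43|E|^{3/2}$, formula \eqref{KSscaled} gives
\[
\cK(\mu_{0,V}|\mu_0)+\frac43\sum_{j\le n}|E_j|^{3/2}\le\lim\cS(J)=\frac14\|V\|^2 .
\]
The points were arbitrary. So the support is discrete in $(-\infty,0)$, and the claim follows.

\medskip\noindent\emph{Step 2: if $\cE_0(\mu)<\infty$, there is $V\in L^2$ with $\mu_{0,V}=\mu$ and $\frac14\|V\|^2\le\cE_0(\mu)$.}
Write $\mu=f\mu_0+\mu_s$. Then $f>0$ $\mu_0$-almost everywhere and $\mu_s$ is finite. The points $E_j$ are bounded and can accumulate only at zero. Set
\[
\tilde\mu_h=f\mu_0^h+\mathbf 1_{(-\infty,4h^{-2})}\,\mu_s,\qquad t_h=h^3\tilde\mu_h(\R).
\]
The measure $t_h^{-1}\tilde\mu_h$ has mass $h^{-3}$ and infinite compact support, so it equals $\mu_J$ for some Jacobi matrix $J$. This matrix has essential spectrum $[-2,2]$ and $\mathcal R(J)=0$. Expanding the definition of $\cK$, and then using $\mu_0^h\le\mu_0$, we get
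\[
\cK(\mu_J|\mu_0^h)+h^{-3}G(t_h)=\cK(\tilde\mu_h|\mu_0^h)\le\cK(\mu|\mu_0).
\]
In particular $t_h\to1$, and so $\mu_J\to\mu$ vaguely. The negative eigenvalues of $H_J$ are exactly the $E_j$. By \eqref{KSscaled} and dominated convergence, $\limsup\cS(J)\le\cE_0(\mu)$. We pass to a subsequence along which $V_J\wto V$. Parts (i) and (ii) of Proposition \ref{key} then give the claim.

\medskip\noindent\emph{Step 3: conclusion.}
Let $V$ be locally integrable and limit point at infinity. Suppose one side of \eqref{sumfree} is finite. By Step 1, $\cE_0(\mu_{0,V})$ is then finite. Step 2 gives $\tilde V\in L^2$ with the same spectral measure as $V$ and with $\frac14\|\tilde V\|^2\le\cE_0(\mu_{0,V})$. By Theorem \ref{BM}, $\tilde V=V$. Together with Step 1 this proves \eqref{sumfree}. The map $V\mapsto\mu_{0,V}$ is onto by Step 2 and one-to-one by Theorem \ref{BM}. \qed

\subsection{Proof of Theorem \ref{thairy} and Corollary \ref{corspec}}

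Here $\theta=1$, and we write $\delta_k=\lam_k-a_k$. We will use the properties of $\cD$ proved in Section \ref{secspace}.

\medskip\noindent\emph{Step 1: $\cE_1(\lam(V),\nu(V))\le\frac14\|V\|^2$ for $V\in L^2$.}
Take $J$ from Lemma \ref{recovery}. By Proposition \ref{key}(iii) and \eqref{zeros}, $r^J_{jk}\to r_{jk}$ for all $j,k$. All terms in Proposition \ref{hermite} are nonnegative, so the claim follows from Fatou's lemma.

\medskip\noindent\emph{Step 2: each $(\lam,\nu)\in\cD$ is the data of some $V\in L^2$ with $\frac14\|V\|^2\le\cE_1(\lam,\nu)$.}
Suppose first that $\delta_k=0$ and $\nu_k=1$ for all $k>n$. Let $\sigma=\sum_k(\nu_k-1)$, and define $J$ by
\[
\lam_k^J=a_k^h+\delta_k,\qquad \nu_k^J=\frac{\nu_k}{1+\sigma/N},\qquad 1\le k\le N .
\]
The weights sum to $N$. By \eqref{zeros}, the $\lam_k^J$ are strictly increasing for small $h$. So $J$ exists.

We take the limit in Proposition \ref{hermite}. The last sum there is $O(h)$. The diagonal terms give
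\[
\sum_kG(\nu_k^J)=-\sum_{k\le n}\log\nu_k+N\log(1+\sigma/N)\longrightarrow\sum_kG(\nu_k).
\]
The off-diagonal terms with $j,k>n$ vanish. For $j\le n$ and all $k$ larger than a fixed constant, \eqref{zeros} gives $|r_{jk}^J-1|\le Ck^{-2/3}\le1/2$, and hence $G(r^J_{jk})\le Ck^{-4/3}$. By dominated convergence, $\cS(J)\to\cE_1(\lam,\nu)$. We pass to a subsequence along which $V_J\wto V$. By Proposition \ref{key}, this $V$ has the required data and satisfies the bound.

By Lemma \ref{density}, a general point of $\cD$ is a limit in $\cD$ of data of the above kind, and $\cE_1$ converges along the approximating sequence. The corresponding potentials are bounded in $L^2$. Let $V$ be a weak limit point. It satisfies the bound, and by Corollary \ref{weakcont} its data are $(\lam,\nu)$.

\medskip\noindent\emph{Step 3: the bijection and the identity.}
Let $V\in L^2$ have data $(\lam,\nu)$. By Step 1, all but finitely many $r_{jk}$ lie in $[1/2,2]$, where $G(t)$ is comparable to $(t-1)^2$. So $\sum(r_{jk}-1)^2<\infty$. By Lemma \ref{hardy}, $\delta_k$ converges to some constant $\gamma$. The pair $(\lam-\gamma,\nu)$ has the same array $(r_{jk})$ and belongs to $\cD$.

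By Step 2, this pair is the data of some $\tilde V\in L^2$ with $\frac14\|\tilde V\|^2\le\cE_1(\lam,\nu)$. The potentials $x+V$ and $x+\tilde V+\gamma$ have the same spectral measure, so $V=\tilde V+\gamma$ by Theorem \ref{BM}. Both $V$ and $\tilde V$ are in $L^2$, which forces $\gamma=0$. Thus $(\lam,\nu)\in\cD$, and Steps 1 and 2 give \eqref{sumairy}. The map is onto by Step 2 and one-to-one by Theorem \ref{BM}.

\medskip\noindent\emph{Step 4: continuity.}
Let $V_n\to V$ in $L^2$, with arrays $r^n$ and $r$. By Corollary \ref{weakcont}, $r^n\to r$ entrywise. By \eqref{sumairy}, $\sum G(r^n_{jk})\to\sum G(r_{jk})$. In particular all the entries lie in a fixed compact subset of $(0,\infty)$, so that
\[
(r_{jk}^n-r_{jk})^2\le C\big(G(r^n_{jk})+G(r_{jk})\big).
\]
The generalized dominated convergence theorem gives $r^n-r\to0$ in $\ell^2$.

Conversely, suppose the data of $V_n$ converge in $\cD$ to the data of $V$. Then $\|V_n\|\to\|V\|$, by \eqref{sumairy} and Lemma \ref{density}. Every weak limit point of $V_n$ has the data of $V$, by Corollary \ref{weakcont}, and so equals $V$. Weak convergence and convergence of the norms give $V_n\to V$. \qed

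\begin{proof}[Proof of Corollary \ref{corspec}]
As in Step 3, $I(\lam)<\infty$ is equivalent to $(\lam,\mathbf 1)\in\cD$, where $\mathbf 1=(1,1,\dots)$. Formula \eqref{sumairy} reads $\|V\|^2=8I(\lam)+4\sum_kG(\nu_k)$. This proves the first part.

For the second part, a minimizer exists by weak compactness and Corollary \ref{weakcont}. Any minimizer has $\nu=\mathbf 1$, and its spectrum minimizes $I$ over $K$. The set $\{I<\infty\}$ is convex. The function $I$ is strictly convex on it, because $G$ is strictly convex and the differences $\lam_j-\lam_k$ determine $\lam$ when $\delta_k\to0$. So the minimizing spectrum is unique, and hence so is the potential.
\end{proof}

\subsection{Proof of Theorem \ref{thldp}}

In Section \ref{secrough} we introduce a separable Banach space $\cB$ of continuous paths, and a continuous map $\cB\to\R^\N$ that sends $y$ to the eigenvalues of $-d^2/dx^2+x+y'$. It sends $2\beta^{-1/2}B$ to $\Lambda^\beta$, and it sends $\int_0^\cdot V$ to $\lam(V)$.

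Wiener measure is a centered Gaussian measure on $\cB$. Its Cameron--Martin space consists of the paths $\int_0^\cdot V$ with $V\in L^2$, with norm $\|V\|$. By Schilder's theorem for Gaussian measures on separable Banach spaces \cite[Section 3.4]{DS}, $2\beta^{-1/2}B$ satisfies the large deviation principle in $\cB$ with speed $\beta$. The rate function is good, and it equals $\|V\|^2/8$ on the Cameron--Martin space and $\infty$ elsewhere. By the contraction principle, $\Lambda^\beta$ satisfies it with the good rate function
\[
\inf\{\|V\|^2/8:\ \lam(V)=\lam\}.
\]
This is $I(\lam)$ by Corollary \ref{corspec}. A second contraction gives the rate function $\Phi$.

For any $s$ we can change finitely many of the $a_k$ to obtain a strictly increasing sequence that starts at $-s$. So $\Phi$ is finite. By Corollary \ref{corspec} with $K=\{\lam_1=-s\}$, the minimum defining $\Phi(s)$ is attained and $V_s$ is unique. The strict convexity of $\Phi$ then follows from that of $I$. Finally, $\lam_1$ is a simple eigenvalue, so it is a continuously differentiable function of $V\in L^2$, with gradient $\psi_1^2\neq0$. The Lagrange multiplier rule gives $V_s=c\psi_1^2$. \qed

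\subsection{Reduction to the Weyl Function}\label{secreduce}

Following \cite{Kiv}, we consider the renormalized corner entry of the resolvent:
\begin{equation}\label{mJ}
m_J(z)=h^{-3}\big[(H_J-z)^{-1}\big]_{11}-h^{-1}=\int\frac{d\mu_J(\lam)}{\lam-z}-h^{-1}.
\end{equation}

\begin{prop}\label{weylconv}
Under the assumptions of Proposition \ref{key}, we have $H_J\ge-C$. Moreover $m_J(z)\to m(z)$ for every $z\notin\R$, where $m$ is the Weyl function of $H_{\theta,V}$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{key}]
(i) Taking imaginary parts at $z=i$ shows that the measures $(1+\lam^2)^{-1}\mu_J$ have bounded mass. Any weak limit point on $\R\cup\{\infty\}$ gives a Herglotz representation of $\Im m$. This representation is unique, so (i) follows from \eqref{weyl}.

(ii) Fix $T>0$. By \eqref{local} and the inequality $U_k^2+W_k^2\ge\frac12(U_k+W_k)^2$,
\[
\cS(J)\ge\Big(\frac14-o(1)\Big)\int_0^TV_J^2 .
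\]
We use the weak lower semicontinuity of the norm and then let $T\to\infty$.

(iii) By Proposition \ref{hermite}, every $G(r^J_{jk})$ is at most $\sup\cS(J)$. So $c\le r_{jk}^J\le C$. Thus the weights $\nu_k^J$ lie in $[c,C]$, and by \eqref{zeros} each gap $\lam_{k+1}^J-\lam_k^J$ stays bounded away from zero. Since $H_J\ge-C$ and the weights are at least $c$, part (i) shows that the number of eigenvalues below any fixed level is bounded.

Take any subsequence along which $\lam_k^J\to\ell_k\in(-\infty,\infty]$ and $\nu_k^J\to n_k>0$ for every $k$. The finite $\ell_k$ are strictly increasing, and the vague limit of $\mu_J$ is $\sum_{\ell_k<\infty}n_k\delta_{\ell_k}$. Comparison with \eqref{atoms} gives $\ell_k=\lam_k(V)$ and $n_k=\nu_k(V)$.
\end{proof}

\subsection{Proof of Proposition \ref{weylconv}}\label{secweyl}

We write $H_J$ as a difference operator. For a sequence $(u_k)_{k\ge0}$ let $(Du)_k=h^{-1}(u_{k+1}-u_k)$ and $\|Du\|^2=h\sum_{k\ge0}|(Du)_k|^2$. Set $W_0=0$. If $\theta=1$, set also $W_N=0$ and $u_k=0$ for $k>N$. Put
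\[
p_k=h^{-2}(2-s_{k-1}-s_k)\ge0 .
\]
Uniformly for $kh$ in a bounded set, we have $s_k\to1$ and $p_k-\theta kh\to0$. For each row index $k$ of $J$, define
\begin{equation}\label{tau}
(\tau u)_k=-\frac{s_k(Du)_k-s_{k-1}(Du)_{k-1}}h+(p_k+U_k)u_k+\frac{W_ku_{k+1}+W_{k-1}u_{k-1}}2 .
\end{equation}
Comparing coefficients shows that
\begin{equation}\label{tauH}
\tau u=H_J(u_k)_{k\ge1}-h^{-2}u_0e_1 .
\end{equation}

\medskip\noindent\emph{Step 1: a lower bound.}
Let $u_0=0$. Summation by parts gives
\[
(H_{J^\circ}u,u)=h\sum_{k\ge0}s_k|(Du)_k|^2+h\sum_{k\ge1}p_k|u_k|^2 .
\]
If $\theta=0$, this equals $\|Du\|^2$. If $\theta=1$, then $s_k\ge2^{-1/2}$ for $k\le N/2$. For $k>N/2$ we have $p_k\ge h^{-2}/4$, and so $|(Du)_k|^2\le8(p_k|u_k|^2+p_{k+1}|u_{k+1}|^2)$, where the second term is absent if $k=N$. In both cases $\|Du\|^2\le16(H_{J^\circ}u,u)$.

Next, $\sup_k|u_k|^2\le2\|u\|\|Du\|$. By \eqref{apriori} and the Cauchy--Schwarz inequality,
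\[
|((H_J-H_{J^\circ})u,u)|\le(\|U\|+\|W\|)\,\|u\|\sup_k|u_k|\le C\|u\|^{3/2}\|Du\|^{1/2}.
\]
Young's inequality now gives
\begin{equation}\label{coercive}
(H_Ju,u)\ge\tfrac1{32}\|Du\|^2-C\|u\|^2 .
\end{equation}
In particular $H_J\ge-C$.

\medskip\noindent\emph{Step 2: the discrete Weyl solution.}
Fix $z\notin\R$. Define $\phi_0=1$ and $(\phi_k)_{k\ge1}=h^{-2}(H_J-z)^{-1}e_1$. By \eqref{tauH} and \eqref{mJ},
\[
\tau\phi=z\phi,\qquad (D\phi)_0=m_J(z).
\]
Let $\chi$ be a smooth compactly supported function on $[0,\infty)$ with $\chi(0)=1$, and let $\chi_k=\chi(kh)$. On the support of $\chi$, the numbers $p_k$ and $h^{-1}(s_k-s_{k-1})$ are bounded. So \eqref{tau} and \eqref{apriori} give $\|(\tau-z)\chi\|\le C$.

The sequence $u=\phi-\chi$ has $u_0=0$, and it satisfies $(H_J-z)u=-(\tau-z)\chi$. Hence $\|u\|\le C/|\Im z|$ and $\|H_Ju\|$ is bounded. By \eqref{coercive}, $\|Du\|$ is bounded as well.

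Let $\phi^h$ be the piecewise linear function with $\phi^h(kh)=\phi_k$. We have shown that $\phi^h$ is bounded in $H^1(\R_+)$. So every subsequence has a further subsequence along which $\phi^h$ converges locally uniformly to some $\varphi\in L^2$ with $\varphi(0)=1$. We work along such a subsequence.

\medskip\noindent\emph{Step 3: the derivative at the origin.}
Let $x\ge0$ and $k=\lfloor x/h\rfloor$. Summing the equation $\tau\phi=z\phi$ over the rows $1,\dots,k$ gives
\begin{equation}\label{summed}
s_k(D\phi)_k=m_J(z)+R_h(x),
\end{equation}
where
\[
R_h(x)=h\sum_{j=1}^k\Big((p_j+U_j-z)\phi_j+\frac{W_j\phi_{j+1}+W_{j-1}\phi_{j-1}}2\Big).
\]
By the Cauchy--Schwarz inequality, $R_h$ is bounded on compact sets, uniformly in $h$. We may replace $\phi_j$ and $\phi_{j\pm1}$ in $R_h$ by the values of $\varphi$ at a cost $o(1)$, because $U$ and $W$ are bounded in $L^2$ and $\phi^h\to\varphi$ locally uniformly. Shifting the index in the last term costs an additional $O(h|W_k|)=O(h^{1/2})$. Since $U+W\wto V$, we obtain
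\[
R_h(x)\to R(x):=\int_0^x(\theta t+V(t)-z)\varphi(t)\,dt .
\]
We divide \eqref{summed} by $s_k$ and integrate in $x$. This yields
\[
\phi^h(x)-1=(x+o(1))\,m_J(z)+\int_0^xR(t)\,dt+o(1).
\]
Taking $x=1$ shows that $m_J(z)$ converges to a limit $m_*$. For general $x$ we then get $\varphi(x)=1+m_*x+\int_0^xR$.

Thus $\varphi$ is an $L^2$ solution of $-\varphi''+(\theta x+V)\varphi=z\varphi$ with $\varphi(0)=1$ and $\varphi'(0)=m_*$. It follows that $\varphi=\varphi_z$ and $m_*=m(z)$. This limit does not depend on the subsequence, so the proof is complete. \qed

\section{Preliminaries on the Operators and Their Spectral Data}\label{secprelim}

\subsection{Weyl Solutions and Uniqueness}

Let $V\in L^2$. For $u\in H^1(\R_+)$ we have $\sup|u|^2\le2\|u\|\|u'\|$, and hence
\[
\int|V||u|^2\le\sqrt2\,\|V\|\,\|u\|^{3/2}\|u'\|^{1/2}.
\]
So the form $\int|u'|^2+(\theta x+V)|u|^2$ is closed and bounded below on the space of $u\in H^1$ with $u(0)=0$ and $\theta\int x|u|^2<\infty$. A semibounded Schr\"odinger expression is limit point at infinity, and $H_{\theta,V}$ is the operator of this form. The existence and uniqueness of $\varphi_z$ and the representation \eqref{weyl} are then standard Weyl--Titchmarsh theory. See \cite{EGNT} for these facts.

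If $\theta=1$, the form domain embeds compactly in $L^2$, so the spectrum is discrete. Integration by parts gives $\int\varphi_z\psi_k=\psi_k'(0)/(\lam_k-z)$ and $\Im m(z)=\Im z\,\|\varphi_z\|^2$. Parseval's identity then gives \eqref{atoms}. For $V=0$, the equality $\nu_k=1$ is the identity $\int_0^\infty\Ai(x-a_k)^2dx=\Ai'(-a_k)^2$.

We use the uniqueness theorem of Borg and Marchenko in the following form.

\begin{theorem}[\cite{Mar}; see also \cite{GS}]\label{BM}
Let $q_1,q_2\in L^1_{\rm loc}([0,\infty))$ be real and limit point at infinity. If the Dirichlet operators $-d^2/dx^2+q_1$ and $-d^2/dx^2+q_2$ have the same spectral measure, then $q_1=q_2$ almost everywhere.
\end{theorem}

\subsection{The Space of Spectral Data}\label{secspace}

The Airy zeros satisfy $a_k\asymp k^{2/3}$ and $a_{k+1}-a_k\asymp k^{-1/3}$. For a real sequence $\delta$, put
\[
[\delta]^2=\sum_{j\ne k}\Big(\frac{\delta_j-\delta_k}{a_j-a_k}\Big)^2 .
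\]
If $\delta=\lam-a$, this is $\sum_{j\ne k}(r_{jk}-1)^2$. We begin with an inequality of Hardy type.

\begin{lem}\label{hardy}
If $[\delta]<\infty$, then $\delta_k$ converges to a limit $\gamma$, and
\[
\sum_kk^{-1/3}(\delta_k-\gamma)^2\le C[\delta]^2 .
\]
\end{lem}

\begin{proof}
Let $A_n=\{k:2^n\le k<2^{n+1}\}$ for $n\ge0$, and let $\gamma_n$ be the mean of $\delta$ over $A_n$. Let $\varepsilon_n$ be the part of the sum $[\delta]^2$ with $j,k\in A_n\cup A_{n+1}$. Then $\sum_n\varepsilon_n\le2[\delta]^2$. For such $j,k$ we have $|a_j-a_k|\le C2^{2n/3}$, and therefore
\[
\sum_{k\in A_n}(\delta_k-\gamma_n)^2\le C2^{n/3}\varepsilon_n,\qquad(\gamma_{n+1}-\gamma_n)^2\le C2^{-2n/3}\varepsilon_n .
\]
The second bound shows that $\gamma_n$ has a limit $\gamma$, and that
\[
2^{n/3}|\gamma_n-\gamma|\le C\sum_{l\ge n}2^{-(l-n)/3}\varepsilon_l^{1/2}.
\]
By Young's convolution inequality, $\sum_n2^{2n/3}(\gamma_n-\gamma)^2\le C[\delta]^2$. Combined with the first bound, this proves the stated inequality.

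Now put $\eta_k=\delta_k-\gamma$. The terms of $[\delta]^2$ with $j=k+1$ give $\sum k^{2/3}(\eta_{k+1}-\eta_k)^2<\infty$. We also have $\sum k^{-2/3}\eta_k^2<\infty$. By the Cauchy--Schwarz inequality, $\sum|\eta_{k+1}^2-\eta_k^2|<\infty$. So $\eta_k^2$ converges. Its limit is zero, because $\sum k^{-1/3}\eta_k^2<\infty$.
\end{proof}

\begin{lem}\label{density}
Convergence in $\cD$ implies convergence of each $\lam_k$ and $\nu_k$, and $\cE_1$ is finite and continuous on $\cD$. The pairs with $\lam_k=a_k$ and $\nu_k=1$ for all large $k$ are dense in $\cD$.
\end{lem}

\begin{proof}
The convergence of the $\nu_k$ is immediate. That of the $\lam_k$ follows from Lemma \ref{hardy}, applied to differences, for which $\gamma=0$.

At a point of $\cD$, the entries $r_{jk}$ are positive and $r-1\in\ell^2$. So they lie in a compact subset of $(0,\infty)$. All arrays in a small $\ell^2$ neighborhood then have their entries in a common compact subset, on which $|G'(t)|\le C|t-1|$. This shows that $\cE_1$ is finite and continuous. It also shows that the positivity of the entries survives small perturbations.

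For the density, it therefore suffices to approximate $\nu-1$ in $\ell^2$, and $\delta$ in the seminorm $[\,\cdot\,]$, by finitely supported sequences. The first is clear. For the second, let $\chi_k=\min(1,(2-a_k/L)_+)$ with $L$ large, and let $\delta'=(1-\chi)\delta$. For $j<k$,
\[
\delta_j'-\delta_k'=(1-\chi_k)(\delta_j-\delta_k)+(\chi_k-\chi_j)\delta_j .
\]
The contribution of the first term to $[\delta']^2$ tends to zero as $L\to\infty$, by dominated convergence. The second term vanishes unless $a_j\le2L$. In that case
\[
\sum_{k>j}\Big(\frac{\chi_k-\chi_j}{a_k-a_j}\Big)^2\le\frac{\#\{k:a_k\le4L\}}{L^2}+\sum_{a_k>4L}\frac4{a_k^2}\le CL^{-1/2}.
\]
So its contribution is at most
\[
C\sum_{a_j\le2L}(a_j/L)^{1/2}\,j^{-1/3}\delta_j^2 .
\]
This tends to zero by Lemma \ref{hardy} and dominated convergence.
\end{proof}

\subsection{Distributional Potentials}\label{secrough}

For a continuous function $y$ on $[0,\infty)$, let $\omega_y(x)=\sup_{0\le t\le1}|y(x+t)-y(x)|$. Let $\cB$ be the space of those $y$ with $y(0)=0$ and $\omega_y(x)=o(\sqrt x)$ as $x\to\infty$, with the norm
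\[
\|y\|_\cB=\sup_{x\ge0}\frac{\omega_y(x)}{\sqrt{1+x}} .
\]
It is isometric to a closed subspace of $C_0([0,\infty)\times[0,1])$, so it is a separable Banach space. It contains $\int_0^\cdot V$ for $V\in L^2$. It also contains almost every Brownian path, since $\omega_B(x)=O(\sqrt{\log x})$ almost surely.

We define the operator with potential $x+y'$ as in \cite{RRV}. Let $\bar y(x)=\int_x^{x+1}y$ and $\|u\|_*^2=\int u'^2+(1+x)u^2$. For real $u$ with $u(0)=0$ and $\|u\|_*<\infty$, put
\[
Q_y(u)=\int\big(u'^2+xu^2\big)+\int\bar y'u^2+2\int(\bar y-y)uu' .
\]
For $y=2\beta^{-1/2}B$ this is the form of the stochastic Airy operator. For $y=\int_0^\cdot V$, an integration by parts shows that it is the form of $H_{1,V}$.

\begin{lem}
For each $k$, the $k$-th min-max value of $Q_y$ is a continuous function of $y\in\cB$.
\end{lem}

\begin{proof}
Both $|\bar y'|$ and $|\bar y-y|$ are bounded by $\omega_y$. Since $Q_y-Q_0$ is linear in $y$, this gives
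\[
|Q_{\tilde y}(u)-Q_y(u)|\le2\|\tilde y-y\|_\cB\|u\|_*^2 .
\]
For fixed $y$ and any $\varepsilon>0$, we have $\omega_y(x)\le\varepsilon\sqrt{1+x}+C_\varepsilon$. Hence $|Q_y(u)-Q_0(u)|\le3\varepsilon\|u\|_*^2+C_\varepsilon'\|u\|^2$. It follows that $\|u\|_*^2\le2Q_y(u)+C_y\|u\|^2$. Therefore
\[
|Q_{\tilde y}(u)-Q_y(u)|\le2\|\tilde y-y\|_\cB\big(2Q_y(u)+C_y\|u\|^2\big),
\]
and the lemma follows from the min-max principle.
\end{proof}

\end{document}
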